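# Tractable Constraint Satisfaction in Matrix Multiplication Time via Minimal Taylor Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Constraint Satisfaction Problem (CSP) on the tractable side of the Dichotomy Theorem can be decided deterministically in time $O(mn^{\omega-1})$. Here $n$ is the number of variables, $m$ is the number of constraints, and $\omega>2$ is any exponent for matrix multiplication. This is the classical bound for solving $m$ linear equations in $n$ unknowns. For inputs of length $L$ it gives $O(L^{2.372})$, improving the recent bound $\widetilde O(L^6)$.

The algorithm combines local propagation with tests in finite $p$-groups. Each test is confined to a part of the instance, and a failed test deletes that whole part. Our main algebraic result is that these confined tests suffice. Its proof uses the theory of minimal Taylor algebras and does not assume the Dichotomy Theorem.

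## 1 Introduction

An instance of the *Constraint Satisfaction Problem* over a finite relational structure $\mathbb A$ of finite signature, the *template*, is a conjunction of atomic formulas. The task is to decide whether it can be satisfied in $\mathbb A$. The dichotomy conjectured by Feder and Vardi [7] was established by Bulatov and by Zhuk. It can be stated using *cyclic* operations, that is, operations of arity at least two that are invariant under cyclic shifts of the arguments.

**Theorem 1.1** (Dichotomy Theorem [6, 19], see also [2]). *If the core of $\mathbb A$ has an idempotent cyclic polymorphism, then the CSP over $\mathbb A$ is solvable in polynomial time. Otherwise it is NP-complete.*

The theorem leaves open how hard the tractable problems are. In both original algorithms the exponent of the running time grows with the template. Barto, Brady, Bulatov, Kozik and Zhuk [1] introduced *minimal Taylor algebras*, which describe the hardest tractable CSPs. They hoped that this theory would lead to a more natural proof of the dichotomy and to a simpler and faster algorithm.

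Recently Zhuk [20] showed that a singleton version of arc consistency, combined with a level of the affine hierarchy, solves all tractable CSPs. From this work Bodirsky [4] derived a running time of $\widetilde O(L^6)$ on inputs of length $L$.

We bring the running time down to that of linear algebra. Fix a real number $\omega>2$ such that $k\times k$ matrices over every finite prime field can be multiplied in time $O(k^\omega)$. One may take $\omega=2.372$ [17]. Time is measured on a word RAM, and implicit constants depend on the template.

**Theorem 1.2.** *If the core of $\mathbb A$ has an idempotent cyclic polymorphism, then instances of the CSP over $\mathbb A$ with $n$ variables and $m$ constraints can be decided deterministically in time $O(mn^{\omega-1})$.*

With ordinary Gaussian elimination the same algorithm takes time $O(mn^2)$. Even for Mal'cev templates, the latter bound was obtained only recently, by Lagerkvist [14].

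### 1.1 The algorithm

A singleton algorithm performs a computation on the whole instance for every value of every variable. It may gain only one deletion from all this work.

Our algorithm instead examines *sheets*. A sheet is a connected family of subsets of the domains such that a solution entering one of the subsets must enter all of them. The sheets have linear total size, and each is tested once for solvability in a $p$-group, with no variable fixed. A large failed test is paid for by a large deletion. If small sheets are always tested first, then all the repetitions together cost no more than one test of full size.

### 1.2 Minimal targets

The difficulty is to prove that so little testing is enough. We show that a consistent instance contains a *minimal target*, a subinstance on which the whole instance acts by maps. The theory of minimal Taylor algebras shows that the target has a Mal'cev polymorphism. A gluing argument, which assembles endomorphisms from solutions of sheets, shows that it is nilpotent. The $p$-group tests then force it to be a single solution.

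### 1.3 Related work

Several ingredients are borrowed.

- The $p$-group test is a version of the word test of Bodirsky [4], which builds on work of Barto, Kompatscher and Zhuk described in [20].
- Sheets resemble the non-linked subinstances in Zhuk's notion of irreducibility [19]. That notion requires every value of such a subinstance to extend to a true solution.
- Obtaining endomorphisms by solving instances over retracts is an idea of Maróti [15].
- Lemma 7.3 uses a terminal component argument as in the theory of bounded width [13].
- The characters of Subsection 7.4 adapt the minimal sets of tame congruence theory [10] and Bulatov's separation of prime quotients [6].

Zhuk [20] also reports independent announcements of simple algorithms, by Peng and Wu and by Anthropic. We have not seen these texts, and individual steps below may overlap with them. The contributions of this paper are the sufficiency of confined tests (Theorem 3.1) and the resulting running time.

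### 1.4 Organization of the paper

Part I gives the definitions, the algorithm and the main intermediate statements. Part II lists the results we quote and contains the proofs.

# Part I. Main results

## 2 Basics

### 2.1 Instances as systems

A *diagram* $I$ consists of a finite directed multigraph, a finite set $I_v$ for each node $v$, and a map $I_u\to I_v$ for each arc $u\to v$. We write $\pi$ for the map of whichever arc is under discussion. A *solution* is a family $s_v\in I_v$ with $\pi(s_u)=s_v$ for all arcs.

A CSP instance gives a diagram with the same solutions. It has a node for each variable, carrying the domain, and a node for each constraint, carrying the relation. The arcs are the coordinate projections.

A *system* is a diagram whose sets are nonempty and whose maps are surjective. A *subsystem* is a family of nonempty subsets with $\pi(S_u)=S_v$ for all arcs. A *homomorphism* between systems on the same graph is a family of maps commuting with the maps $\pi$. Products are taken node by node, and a *polymorphism* is a homomorphism $I^k\to I$. A system is *Taylor* if it has an idempotent cyclic polymorphism.

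Walks may traverse arcs in either direction, and connectivity is understood accordingly. A *lift* of a walk chooses an element at each position so that, on each traversed arc, the element at the tail maps to the element at the head. In a system, every walk can be lifted from any starting element. A system is *cycle-consistent* if every closed walk at a node $v$ has a lift from $a$ to $a$, for every $a\in I_v$.

### 2.2 Sheets

**Definition 2.1.** The *sheet graph* of a system $I$ has nodes $(v,S)$, where $\emptyset\ne S\subseteq I_v$. For each arc $u\to v$ and each such $S$ it has an arc $(u,\pi^{-1}(S))\to(v,S)$. Placing the set $S$ at $(v,S)$ gives a system. Its connected components are the *sheets* of $I$.

For example, take a connected system of linear equations over $\{0,1\}$, and let every constraint also accept the tuple $(\bot,\dots,\bot)$. The sets $\{0,1\}$ then belong to one sheet, which is the original linear system.

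### 2.3 Solutions in $p$-groups

Fix $D\ge2$. In the application, $D$ bounds the sizes of the domain and of the relations of the template.

For a prime $p\le D$ and a finite set $X$, let $G_p(X)$ be the free group on $X$ in the variety generated by a Sylow $p$-subgroup of the symmetric group on $D$ points. It is a finite $p$-group. Each map $X\to Y$ induces a homomorphism $G_p(X)\to G_p(Y)$. The *degree* is the homomorphism $G_p(X)\to\mathbb Z/p$ sending every generator to $1$.

**Definition 2.2.** A *$p$-solution* of a system $I$ is a family $w_v\in G_p(I_v)$ of elements of degree $1$ with $\pi(w_u)=w_v$ for all arcs. A system is *consistent* if it is cycle-consistent and each of its sheets has a $p$-solution for every prime $p\le D$.

A solution is a $p$-solution, and homomorphisms carry $p$-solutions to $p$-solutions.

## 3 The algorithm

Correctness rests on the following theorem.

**Theorem 3.1** (The Sheet Theorem). *Every consistent Taylor system whose sets have at most $D$ elements has a solution.*

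Replace the template by its core. Discard unused variables and treat the connected components of the instance separately. The algorithm deletes elements from the diagram $I$ of the instance by three rules.

- **(R1)** For an arc $u\to x$, delete the tuples at $u$ whose image has been deleted, and the values at $x$ that have no preimage.
- **(R2)** For a variable $x$ and $a\in I_x$, let $I^{x,a}$ be what would remain after deleting the other values of $x$ and exhausting (R1). Delete a tuple $r\in I_u$ if $r\notin I_u^{x,\pi(r)}$ for some arc $u\to x$.
- **(R3)** If a sheet has no $p$-solution for some prime $p\le D$, then for each of its nodes $(v,S)$ delete $S$ from $I_v$.

A *round* first exhausts (R1) and (R2), and rejects if a set becomes empty. It then computes the sheets and tests them in increasing order of their number of variable nodes. At the first failure it applies (R3) and starts a new round. If no sheet fails, the algorithm accepts.

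**Proposition 3.2.** *Whether a sheet with $n_0\ge1$ variable nodes and $m_0\ge1$ constraint nodes has a $p$-solution can be decided in time $O(m_0n_0^{\omega-1})$.*

The remaining sheets are single nodes and always pass. Section 6 proves Proposition 3.2 and derives Theorem 1.2 from Theorem 3.1.

## 4 Minimal targets

We prove Theorem 3.1 in a stronger form that is suitable for induction.

**Definition 4.1.** Let $T$ be a subsystem of $I$. An *action* on $T$ is a homomorphism $F\colon T\times I^l\to T$, where $l\ge0$. Let $M_v$ be the set of all maps
$$F_v(\cdot,\mathbf a)\colon T_v\to T_v,$$
where $F$ is an action and $\mathbf a\in I_v^l$. We call $T$ a *target* in $I$ if $T$ is Taylor and every $M_v$ contains a constant map.

The polymorphism that makes $T$ Taylor need not extend to $I$. A Taylor system is a target in itself, by the action $F(x,a)=a$. Hence the next theorem implies Theorem 3.1.

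**Theorem 4.2.** *Let $I$ be a consistent Taylor system whose sets have at most $d\le D$ elements. Then every target in $I$ has a solution.*

The case $d=1$ is trivial. For the inductive step we work under the following assumption.

> **(∗)** We have $2\le d\le D$, and Theorem 4.2 holds for $d-1$. The system $I$ is as in Theorem 4.2, and $T$ is an inclusion-minimal target in $I$.

**Proposition 4.3.** *Under (∗), every endomorphism of $T$ is bijective, and every $M_v$ contains all constant maps.*

We will produce endomorphisms of $T$ by solving smaller systems. The next theorem restricts the automorphisms that can arise in this way. It requires no consistency. An operation on an abelian group is *affine* if it has the form $\sum r_ix_i$, where the $r_i$ are endomorphisms with sum $1$.

**Theorem 4.4.** *Let $T$ be a Taylor system whose endomorphisms form a group $G$, and let polymorphisms act on $G$ pointwise. Then $T$ has an idempotent cyclic polymorphism $w$ with the following property. For any distinct $g,g'\in G$, the subalgebra of $(G;w)$ that they generate has a homomorphism separating them into an abelian group equipped with an affine operation.*

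A *Mal'cev operation* is a ternary operation with $[x,y,y]=[y,y,x]=x$.

**Theorem 4.5.** *Under (∗), $T$ has a Mal'cev polymorphism $[\cdot,\cdot,\cdot]$.*

The next theorem turns solutions of separate sheets into global information.

**Theorem 4.6.** *Under (∗), there is a retraction $I\to T$, and all the algebras $(T_v;[\cdot,\cdot,\cdot])$ are nilpotent.*

**Proposition 4.7.** *Let $T$ be a system with sets of size at most $D$ and with a Mal'cev polymorphism that makes every $T_v$ nilpotent. Suppose that $T$ has a $p$-solution for every prime $p\le D$ and that all its endomorphisms are bijective. Then all its sets are singletons.*

These statements complete the induction. The connected components of $I$ are sheets, so $I$ has $p$-solutions, and the retraction carries them to $T$. By Proposition 4.7, $T$ is a single solution. Every target contains a minimal one, so Theorem 4.2 follows.

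# Part II. Technical details

## 5 Preliminaries

All algebras are finite. Put $N=D!$, so that $f^N$ is idempotent under composition for every self-map $f$ of a set with at most $D$ elements.

### 5.1 Minimal Taylor algebras

An idempotent algebra is *Taylor* if and only if it has a cyclic term operation. It then has one of every prime arity larger than its size [2]. It is *minimal Taylor* if it is Taylor and no proper reduct is. In that case every cyclic term operation generates its clone. We apply these notions to a system through the algebra $\prod_v I_v$.

A pair $(a,b)$ is an *edge* if the subalgebra $\mathbf E$ generated by $a,b$ has a proper congruence $\theta$ of one of three kinds:

- a term acts on $\{a/\theta,b/\theta\}$ as a semilattice operation with top $b/\theta$ (a *semilattice edge*);
- a term acts on this set as the majority operation (a *majority edge*);
- $\mathbf E/\theta$ is abelian (an *abelian edge*).

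A set $B$ is *stable* under the edge if, for every such $\theta$ for which $a/\theta$ meets $B$, all $\theta$-classes meet $B$.

**Fact 5.1** ([1]). *Every Taylor algebra has a minimal Taylor reduct (Proposition 5.2 there). The following hold for a minimal Taylor algebra $\mathbf A$.*

- *(a) Its subalgebras and quotients are minimal Taylor. A subset that is closed under a term operation, and is Taylor with that operation, is a subuniverse (Propositions 5.3 and 5.4).*
- *(b) For an edge, $\mathbf E/\theta$ is term equivalent to a two-element semilattice, a two-element majority algebra, or the affine Mal'cev algebra of a cyclic group, according to its type (Theorem 5.13).*
- *(c) A set $B$ is 2-absorbing if and only if it is stable under all edges. It is then a subuniverse, and a term operation takes its value in $B$ whenever an essential argument is in $B$ (Theorems 5.7 and 5.19).*
- *(d) If no subalgebra has a nontrivial 2-absorbing subuniverse, then $\mathbf A$ has no semilattice edges and has a term with $e(y,y,x,x)=e(y,x,y,x)=e(x,x,x,y)=x$ (Theorem 6.2).*
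- *(e) If $\mathbf A$ has neither semilattice nor majority edges, then it has a Mal'cev term (Theorem 6.5).*

Here $B$ is *2-absorbing* if $t(B,A)\cup t(A,B)\subseteq B$ for some binary term $t$.

**Lemma 5.2.** *Let $\mathbf A$ be a nontrivial minimal Taylor algebra and $b\in A$. Suppose that for every $a\ne b$ the set $\{b,a\}$ is a subalgebra term equivalent to a semilattice with top $a$. Then $A\setminus\{b\}$ is 2-absorbing.*

*Proof.* Otherwise, by Fact 5.1(c), some edge $(a,a')$ with $a\ne b$ has a witness $\theta$ with the class $\{b\}$. The quotient contains a copy of the semilattice $\{b,a\}$. By Fact 5.1(b) the edge must be a semilattice edge, and the quotient has top $a/\theta$. But its top is $a'/\theta$. ∎

The following construction is due to Bulatov; we follow [5].

**Lemma 5.3.** *For an idempotent binary operation $t$ on a finite set there is a term $x\cdot y$ in $t$, in which $y$ occurs, such that $x\cdot(x\cdot y)=(x\cdot y)\cdot x=x\cdot y$.*

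*Proof.* For binary $f$, let $f^*$ be a positive iterate of $f$ in its second argument such that $f^*(x,f^*(x,y))=f^*(x,y)$. Put $u(x,y)=t^*(x,t^*(y,x))$ and $x\cdot y=u^*(x,y)$. For $z=x\cdot y$ we have $x\cdot z=z$ and $t^*(x,z)=z$. Hence $u(z,x)=z$, and so $z\cdot x=z$. ∎

### 5.2 Simple algebras and Mal'cev algebras

An algebra is *quasiprimal* if every operation preserving the graphs of all isomorphisms between its subalgebras is a term operation. It is *affine* if it is polynomially equivalent to a module. The idempotent term operations of an affine algebra are affine.

**Fact 5.4** (Szendrei [16]). *A finite simple algebra with surjective basic operations and no proper subalgebras is quasiprimal, or affine, or isomorphic to an algebra term equivalent to a matrix power of a unary algebra.*

A nontrivial algebra of the last kind is strongly abelian, so it has no idempotent cyclic term.

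**Fact 5.5** (see [8]). *The following hold for algebras with a common Mal'cev term.*

- *(a) The congruence generated by $(u,u')$ consists of the images of this pair under unary polynomials.*
- *(b) Let $R$ be a subdirect product of finitely many simple nonabelian algebras. Each binary projection of $R$ is full or is the graph of an isomorphism, and $R$ contains every tuple that is compatible with all these projections.*
- *(c) A nilpotent algebra $(A;[\cdot,\cdot,\cdot])$ can be identified with a set $\mathbb Z/p_1\times\dots\times\mathbb Z/p_k$, where the $p_i$ are primes, so that*
$$[x,y,z]_i=x_i-y_i+z_i+\tau_i,$$
*where $\tau_i$ depends only on the first $i-1$ coordinates of $x,y,z$.*

Part (c) is obtained by iterating [8, Proposition 7.1] along the upper central series and refining each abelian group by a composition series.

### 5.3 Constructions that preserve consistency

Given a homomorphism from a finite graph to the sheet graph of $I$, we can pull back the sets and maps. We call the resulting system a *piece* of $I$. For instance, a family of nonempty subsets with $S_u=\pi^{-1}(S_v)$ along all arcs of a subgraph is a piece. So is the pullback of $I$ along any graph homomorphism.

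**Lemma 5.6.**

- *(a) A piece of a consistent system is consistent and has a $p$-solution for every prime $p\le D$.*
- *(b) Suppose that every element of a system $J$ lies in the image of a homomorphism from a consistent system to $J$. Then $J$ is consistent.*
- *(c) A product of two consistent systems is consistent.*

*Proof.* (a) The $p$-solutions of sheets pull back to pieces, and the sheets of a piece are again pieces. A lift in $I$ that starts in a piece stays in it. This gives cycle-consistency.

(b) Homomorphisms carry closed lifts to closed lifts. Given a sheet of $J$, choose a homomorphism $\varphi\colon I\to J$, with $I$ consistent, whose image meets one of its sets. The sets $\varphi_v^{-1}(S)$, for $(v,S)$ in the sheet, are related by preimages along the arcs. By connectivity they are all nonempty. They form a piece of $I$ that maps to the sheet, so the sheet has $p$-solutions.

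(c) Cycle-consistency is clear. Take a sheet of $I\times I'$, and pull $I$ and $I'$ back to its graph. Fix an element $(a,a')$ of the sheet. For a node $k$, let $C_k$ be the set of elements at $k$ reachable from $a$ by lifts of walks. Define $C'_k$ from $a'$ in the same way. Both $C$ and $C'$ are pieces.

We claim that the sheet contains $C\times C'$. Let $(b,b')\in C_k\times C'_k$. A walk that lifts from $a$ to $b$ also lifts from $(a,a')$ to some $(b,b'')$ with $b''\in C'_k$. Some closed walk lifts from $b''$ to $b'$, and it also lifts from $b$ to $b$. The sheet is closed under lifts, so it contains $(b,b')$.

Now take $p$-solutions $w$ of $C$ and $w'$ of $C'$. In $w_k$, substitute for each generator $b$ the image of $w'_k$ under $b'\mapsto(b,b')$. The result lies in $G_p(C_k\times C'_k)$ and has degree $1$. The substitution commutes with the maps $\pi$, so we obtain a $p$-solution of the sheet. ∎

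## 6 Proofs for Section 3: The algorithm

### 6.1 A single test

*Proof of Proposition 3.2.* Let $P$ be the product of the groups $G_p(S)$ over the variable nodes of the sheet. For a constraint node $C$, let $Q_C$ be the product of the groups at the heads of its arcs, and let $H_C\le Q_C$ be the image of the group at $C$. Write $x_C$ for the natural image of $x\in P$ in $Q_C$. Put
$$H=\{x\in P: x_C\in H_C\text{ for all }C\}.$$
By connectivity, all coordinates of an element of $H$ have the same degree. We must decide whether the degree is nonzero somewhere on $H$.

The factors of $P$ and the groups $Q_C$ have bounded order. Fix central series with elementary abelian quotients,
$$P=P_1\ge\dots\ge P_{c+1}=1,\qquad Q_C=Q_{C,1}\ge\dots\ge Q_{C,c+1}=1,$$
where $c$ is a constant and the first series is a product of series of the factors. Put
$$H^i=\{x\in P:x_C\in H_CQ_{C,i}\text{ for all }C\}.$$
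Then $H^1=P$ and $H^{c+1}=H$. By centrality, $H_CQ_{C,i+1}$ is normal in $H_CQ_{C,i}$ with elementary abelian quotient. Thus $H^{i+1}$ is the kernel of a homomorphism from $H^i$ to a vector space of dimension $O(m_0)$. This homomorphism can be evaluated in time $O(m_0)$.

Call a computation *fast* if it takes time $O(m_0n_0^{\omega-1})$. Since $n_0=O(m_0)$, computing the kernel of an $O(m_0)\times O(n_0)$ matrix is fast. So is solving $O(n_0)$ linear systems with that matrix [11].

For $K\le P$, let $V_j(K)$ be the image of $K\cap P_j$ in the vector space $P_j/P_{j+1}$, whose dimension is $O(n_0)$. A *description* of $K$ consists, for each $j$, of

- a basis of $V_j(K)$, and
- a fast procedure that takes $O(n_0)$ vectors of $V_j(K)$ and returns preimages in $K\cap P_j$.

The group $P$ has a description by table lookup. Given a description of $K$ and a homomorphism $o\colon K\to W$ as above, we construct a description of $\ker o$.

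Lift all the bases and evaluate $o$ on the lifts. The lifts at levels $j,\dots,c$ generate $K\cap P_j$. We therefore obtain spanning sets of the spaces $W_j=o(K\cap P_j)$, as well as the induced linear maps
$$o_j\colon V_j(K)\to W/W_{j+1}.$$
The image of $o_j$ is $W_j/W_{j+1}$ and its kernel is $V_j(\ker o)$. This gives the new bases.

To lift a vector of $V_j(\ker o)$, first lift it to $x\in K\cap P_j$, so that $o(x)\in W_{j+1}$. Then do the following for $k=j+1,\dots,c$. Solve $o_k(v)=o(x)+W_{k+1}$, lift $v$ to $y\in K\cap P_k$, and replace $x$ by $xy^{-1}$. After this step $o(x)\in W_{k+1}$. At the end $o(x)=0$, and $xP_{j+1}$ has not changed. For $O(n_0)$ vectors at once, this takes a bounded number of fast computations.

After $c$ applications we have a description of $H$. Lifting its bases gives generators of $H$, and we inspect their degrees. ∎

### 6.2 The whole computation

*Proof of Theorem 1.2 from Theorem 3.1.* **Correctness.** Rules (R1) and (R2) delete no element of a solution. A solution that enters one set of a sheet enters all of them, and then gives a $p$-solution of the sheet. So (R3) also preserves all solutions, and rejection is correct.

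Suppose the algorithm accepts, and let $I$ be the remaining system. By (R1) and (R2), each $I^{x,a}$ is a subsystem. It has the set $\{a\}$ at $x$, and for each arc $u\to x$ it contains all tuples at $u$ that map to $a$.

A closed walk at a variable $x$ lifts from $a$ to $a$ inside $I^{x,a}$. Now take $r\in I_u$ and a closed walk at the constraint $u$ whose first arc is $u\to x$. Lift the rest of the walk backwards from $r$ inside $I^{x,\pi(r)}$. This lift reaches $x$ at $\pi(r)$, so it closes up. Thus $I$ is cycle-consistent, and hence consistent.

Close the sets of $I$ under the cyclic polymorphism of the template. The result is a Taylor system inside the original diagram. It is covered by the images of powers of $I$ under term operations, so it is consistent by Lemma 5.6. By Theorem 3.1 it has a solution.

**Running time.** Maintain $I$ and the $O(n)$ diagrams $I^{x,a}$ throughout the computation, using support counters as in [3]. Each diagram has size $O(m)$ and only loses elements. Hence (R1) and (R2) cost $O(mn)$ in total.

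Every application of (R3) deletes a value of a variable, so there are $O(n)$ rounds. The sheet graph has size $O(m)$. Computing the sheets and bucket sorting them in all rounds therefore costs $O(mn)$.

Say that a sheet has *level* $j$ if its number of variable nodes lies in $[2^j,2^{j+1})$. By Proposition 3.2, testing all sheets of level $j$ in one round costs $O(m2^{j(\omega-1)})$.

A round that tests a sheet of level $j$ is either the last round or ends with the failure of a sheet of level at least $j$. Such a sheet involves at least $2^{j-D}$ distinct variables, and each of them loses a value. There are at most $Dn$ values, so level $j$ is tested in $O(n/2^j)$ rounds. Since $\omega>2$, the total cost of the tests is
$$\sum_{j:\ 2^j\le 2^Dn}O\!\left(\frac n{2^j}\cdot m\,2^{j(\omega-1)}\right)=O(mn^{\omega-1}).\qquad∎$$

## 7 Proofs for Section 4: Minimal targets

### 7.1 General facts

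Actions can be composed by concatenating their parameters, and they can be substituted into polymorphisms of $T$. Therefore $M_v$ is a monoid that is closed under the pointwise application of polymorphisms. For an arc $u\to v$, every $f\in M_u$ induces a map $\pi_*f\in M_v$. The homomorphism $\pi_*\colon M_u\to M_v$ is surjective, because parameters lift along $\pi$.

*Proof of Proposition 4.3.* A nonbijective endomorphism has an idempotent power $e$ with proper image. Composing the polymorphisms and actions of $T$ with $e$ shows that $e(T)$ is a target. This contradicts minimality.

Let $T^0_v$ be the set of values of the constant maps in $M_v$. These sets are invariant under all polymorphisms and actions. They form a subsystem: a constant in $M_v$ lifts to a member of $M_u$, which can be made constant by precomposing it with a constant. Thus $T^0$ is a target, and $T^0=T$. ∎

Let $w$ be an idempotent cyclic polymorphism and $t$ an idempotent binary polymorphism of a system $X$. A *$(w,t)$-ideal* of $X_v$ is a nonempty set $B$ that is closed under $w$ and satisfies $t(B,X_v)\cup t(X_v,B)\subseteq B$. Any two ideals intersect, so there is a least one. Images and preimages of ideals under $\pi$ are ideals. Hence the least ideals form a subsystem.

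**Lemma 7.1.** *Let $X$ be a target whose monoids contain all constants. Then the least $(w,t)$-ideals form a target. This applies to a minimal target, and to a Taylor system regarded as a target in itself.*

*Proof.* Let $B$ be the subsystem of least ideals. It is Taylor by $w$. Construct $x\cdot y$ from $t$ by Lemma 5.3. Since $y$ occurs in this term, $x\cdot y\in B_v$ whenever $y\in B_v$. So every action $F$ on $X$ gives an action $(y,\mathbf a)\mapsto F(y,\mathbf a)\cdot y$ on $B$. In particular, the monoid of $B_v$ contains $y\mapsto c\cdot y$ for all $c\in X_v$.

For $x,x'\in B_v$ and $c=x\cdot x'$, the map $y\mapsto c\cdot(x\cdot y)$ sends both $x$ and $x'$ to $c$. Composing such maps gives a constant. ∎

Assume (∗), and let $G$ be the automorphism group of $T$. Let $\rho$ be an idempotent binary polymorphism of $T$ with $\rho(b,\rho(b,y))=\rho(b,y)$. We define a system $J^\rho$. Its nodes are the pairs $(v,b)$ with $b\in T_v$. Each arc $u\to v$ gives arcs $(u,b)\to(v,\pi(b))$, with the restricted map $\pi$. The set at $(v,b)$ is $\rho(b,T_v)$.

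**Lemma 7.2.** *The system $J^\rho$ is consistent and Taylor. Its solutions are the $g\in G$ with $\rho(\mathrm{id},g)=g$.*

*Proof.* If $w$ is an idempotent cyclic polymorphism of $T$, then the operations $\rho(b,w(\cdot,\dots,\cdot))$ form one of $J^\rho$.

The pullback of $I^l$ to the graph of $J^\rho$ is consistent by Lemma 5.6(a) and (c). Each action $F$ maps it homomorphically to $J^\rho$ by $\mathbf a\mapsto\rho(b,F_v(b,\mathbf a))$. These images cover $J^\rho$, because $M_v$ contains all constants. Now apply Lemma 5.6(b).

A solution is an endomorphism $g$ of $T$ with $g_v(b)\in\rho(b,T_v)$ for all $(v,b)$. It is bijective by Proposition 4.3. ∎

### 7.2 Automorphisms

*Proof of Theorem 4.4.* Unary polymorphisms act on $G$ by left multiplication. The idempotent polymorphisms are those with $f(1,\dots,1)=1$. Denote their clone by $\mathscr P$.

**Layers.** Suppose a subgroup $L\le G$ is closed under $\mathscr P$. Then all polymorphisms preserve the partition into left cosets of $L$. Indeed, if $g=f(g_1,\dots,g_k)$, then $g^{-1}f(g_1x_1,\dots,g_kx_k)$ belongs to $\mathscr P$ and so preserves $L$.

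Choose a maximal chain $1=G_0<\dots<G_r=G$ of subgroups closed under $\mathscr P$. A *layer* is the set of left cosets of $G_{i-1}$ inside one left coset of $G_i$, regarded as an algebra with operations $\mathscr P$. Conjugation by an element of $G$ permutes $\mathscr P$. Hence left multiplication identifies the clones of all layers with the same index $i$.

Consider $H=G_i/G_{i-1}$ with all the polymorphisms satisfying $f(1,\dots,1)\in G_i$. Its unary term operations are the left multiplications. So its operations are surjective and it has no proper subalgebras. A congruence of $H$ is the coset partition of an intermediate subgroup closed under $\mathscr P$, so $H$ is simple. By Fact 5.4, $H$ is affine or quasiprimal. Every idempotent term operation $f$ of $H$ is induced by a member of $\mathscr P$, namely $f(1,\dots,1)^{-1}f$.

Suppose that $H$ is quasiprimal. Its automorphism group $\Gamma$ acts freely, since fixed points form a subuniverse. Its term operations are all the operations commuting with $\Gamma$. The group $\Gamma$ is also transitive, since otherwise mapping one orbit onto another would give a noninjective unary term operation. So $\Gamma$ is regular, and the layer carries all idempotent operations commuting with $\Gamma$.

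The values of such an operation can be prescribed freely on representatives of the orbits of nonconstant tuples. Consequently the layer

- is simple and nonabelian and has a Mal'cev term, since it has the ternary discriminator;
- is generated by any two distinct elements;
- has automorphism group exactly $\Gamma$.

Let $\mathcal H$ be the family of all layers arising from this case.

**A common Mal'cev term.** Let $\mathbf H,\mathbf H'\in\mathcal H$, and let $a,b\in H$ and $c,c'\in H'$. We first find a term with $t(a,b,b)=a$ and $t(c,c,c')=c'$. We may assume $a\ne b$.

Let $R\le\mathbf H\times\mathbf H'$ be generated by $(a,c),(b,c),(b,c')$. Then $H\times\{c\}\subseteq R$. Let $\sigma$ be the automorphism of $\mathbf H$ with $\sigma(b)=a$. The subuniverse
$$\{(y,y'):\exists x\ (x,y)\in R,\ (\sigma(x),y')\in R\}$$
of $\mathbf H'\times\mathbf H'$ contains $(c',c)$, $(c,c)$ and $(c,c')$. As $\mathbf H'$ has a Mal'cev term, it also contains $(c',c')$. So $R$ contains $(x,c')$ and $(\sigma(x),c')$ for some $x$. Since $\sigma(x)\ne x$, we get $H\times\{c'\}\subseteq R$. In particular $(a,c')\in R$, which gives $t$.

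These local terms are combined as in [9]. Call $t$ *good* for two sets of pairs $(X,Y)$ if $t(a,b,b)=a$ for $(a,b)\in X$ and $t(c,c,c')=c'$ for $(c,c')\in Y$. If $t$ is good for $(X,Y)$ and $t'$ is good for $(\{(a,t(a,b,b))\},Y)$, then
$$t'(x,t(x,y,y),t(x,y,z))$$
is good for $(X\cup\{(a,b)\},Y)$. We may thus enlarge $X$ while $|Y|=1$, and then enlarge $Y$ by the symmetric construction. This gives a common Mal'cev term for $\mathcal H$.

**The polymorphism.** On each member of $\mathcal H$, consider the operation $(x,y,z)\mapsto\sigma(x)$, where $\sigma$ is the automorphism sending $y$ to $z$. If the layer is identified with its automorphism group, this is $zy^{-1}x$. These operations commute with all isomorphisms between members of $\mathcal H$. Apply Fact 5.5(b) to the algebra of ternary term operations, with one coordinate for each nonconstant triple in each member of $\mathcal H$. It shows that a single member of $\mathscr P$ induces all these operations.

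For a large prime $q$, choose $h\in\mathscr P$ that acts on every member of $\mathcal H$ as a cyclic $q$-ary term in $zy^{-1}x$. (If $\mathcal H$ is empty, take a projection.) Let $c\in\mathscr P$ be cyclic of arity $q$. Let $w$ be $c$ applied to the $q$ cyclic shifts of $h$. Then $w$ is cyclic and agrees with $h$ on $\mathcal H$.

Given $g\ne g'$, take the least $i$ with $gG_i=g'G_i$. The subalgebra generated by $g,g'$ maps into the corresponding layer, and the two images are distinct. If the layer comes from the affine case, we are done. Otherwise the two images lie in one coset of a cyclic subgroup of the layer. This coset is closed under $w$, and $w$ is affine on it. ∎

### 7.3 Semilattice and majority edges

**Lemma 7.3.** *Assume Theorem 4.2 for $d-1$. Let $J$ be a consistent Taylor system with sets of size at most $d$, not all singletons. Suppose that $J$ has a solution $z$ and an idempotent binary polymorphism $\wedge$ with $z_v\wedge x=x\wedge z_v=z_v$ for all $v$ and $x\in J_v$. Then $J$ has a solution other than $z$.*

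*Proof.* Let $w$ be an idempotent cyclic polymorphism of $J$. Consider the pairs $(v,S)$ in which $S\subseteq J_v$ is nonempty, is closed under $w$ and $\wedge$, and omits $z_v$. A singleton other than $\{z_v\}$ gives such a pair.

For each arc $u\to v$, allow a move from $(v,S)$ to $(u,\pi^{-1}(S))$. Also allow a move from $(u,S)$ to $(v,\pi(S))$, provided that $z_v\notin\pi(S)$. Choose a strongly connected component that no move leaves.

A sequence of moves from $(v,S)$ to $(v,S')$ implies $S\subseteq S'$, by cycle-consistency. So the component has the form $\{(v,S_v):v\in K\}$. If $u\to v$ and $v\in K$, then $u\in K$ and $S_u=\pi^{-1}(S_v)$. Hence $S$ is a piece on the subgraph induced by $K$. It is consistent and Taylor, and its sets have fewer than $d$ elements.

If $u\to v$ with $u\in K$ and $v\notin K$, then $z_v\in\pi(S_u)$. In this case $S_u\cap\pi^{-1}(z_v)$ is a $(w,\wedge)$-ideal of $S_u$. By Lemma 7.1 and the inductive hypothesis, $S$ has a solution within its least ideals. Extending it by $z$ outside $K$ gives a second solution of $J$. ∎

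*Proof of Theorem 4.5.* Equip $\prod_vT_v$ with the operation from Theorem 4.4. Let $\mathbf L$ be a minimal Taylor reduct, generated by a cyclic operation $w$. The conclusion of Theorem 4.4 remains true for this $w$. The algebras $(T_v;w)$ are minimal Taylor by Fact 5.1(a).

**Semilattice edges.** Put $t(x,y)=w(x,y,\dots,y)$. All arguments of $w$ are essential in every nontrivial subalgebra of $\mathbf L$ or of a factor. By Fact 5.1(c), $t$ therefore witnesses every 2-absorption in these algebras. By Lemma 7.1 and the minimality of $T$, no $T_v$ has a nontrivial 2-absorbing subuniverse.

Construct $\rho(x,y)=x\cdot y$ from $t$ by Lemma 5.3, and consider $J^\rho$. For $a\in b\cdot T_v$ we have $b\cdot a=a\cdot b=a$. By Fact 5.1(a), $\{b,a\}$ is a subalgebra term equivalent to a semilattice with top $a$. Lemma 5.2 now shows that $b\cdot T_v\ne T_v$ unless $|T_v|=1$. Thus the sets of $J^\rho$ have fewer than $d$ elements.

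Equip $J^\rho$ with a minimal Taylor reduct of its polymorphism $\rho(b,w(\cdot,\dots,\cdot))$, generated by a cyclic operation $w'$. Put $t'(x,y)=w'(x,y,\dots,y)$. The sets $\{b,a\}$ are still semilattice subalgebras with top $a$. By Lemma 5.2 and Fact 5.1(c), the least $(w',t')$-ideal at $(v,b)$ omits $b$ unless $b\cdot T_v=\{b\}$.

By Lemma 7.1 and the inductive hypothesis, $J^\rho$ has a solution $g$ within these ideals. In $G$ we have $\mathrm{id}\cdot g=g\cdot\mathrm{id}=g$. An affine binary operation satisfies $x\cdot y+y\cdot x=x+y$, so Theorem 4.4 forces $g=\mathrm{id}$. Therefore $b\cdot T_v=\{b\}$ for all $(v,b)$. In other words, $x\cdot y=x$ holds in $\mathbf L$.

If a subalgebra of $\mathbf L$ had a nontrivial 2-absorbing subuniverse $B$, then $x\cdot y\in B$ for its elements $x\notin B$ and $y\in B$. This is impossible. By Fact 5.1(d), $\mathbf L$ has no semilattice edges and has a term $e$ as stated there.

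**Majority edges.** Suppose $\mathbf L$ has a majority edge, with two-element quotient $\{0,1\}$. Both $s(b,x,y)=e(x,b,x,y)$ and $s(b,x,y)=e(x,x,b,y)$ satisfy
$$s(b,b,y)=s(b,x,b)=b.\tag{1}$$
On $\{0,1\}$ the operation $e$ is monotone and self-dual. If $e(1,1,0,1)=0$, then $e(0,0,1,0)=1$, and so $e(1,0,1,1)=1$. We can therefore choose $s$ with $s(0,1,1)=1$.

Put $q_b(y)=s(b,y,y)$ and $\rho(b,y)=q_b^N(y)$. On the quotient we have $\rho(0,1)=1$, so some set of $J^\rho$ is not a singleton. At the node $(v,b)$ define
$$x\wedge y=q_b^{2N-1}(s(b,x,y)).$$
This is an idempotent polymorphism of $J^\rho$, and (1) gives $b\wedge x=x\wedge b=b$. Apply Lemma 7.3 with $z=\mathrm{id}$. It gives $g\in G$ with $g\ne\mathrm{id}$ and $\rho(\mathrm{id},g)=g$.

Take the homomorphism from Theorem 4.4 that separates $\mathrm{id}$ and $g$. On its image $s$ is affine and satisfies (1), so
$$s(b,x,y)=s(b,x,b)-s(b,b,b)+s(b,b,y)=b.$$
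Hence $\rho$ is the first projection on this image. This contradicts $\rho(\mathrm{id},g)=g$.

So $\mathbf L$ has no majority edges, and it has a Mal'cev term by Fact 5.1(e). ∎

### 7.4 Gluing

This subsection proves Theorem 4.6. Recall that each $M_v$ contains all constants and is closed under $[\cdot,\cdot,\cdot]$. The word *idempotent* now refers to composition, and the *rank* of a map is the size of its range.

For idempotents write $e'\le e$ if $e'=ee'e$. If also $e'\ne e$, then $e'$ has smaller rank than $e$. An *atom* of $M_v$ is a minimal nonconstant idempotent. The *character* of an atom $\varepsilon$ is the set
$$\{f\in M_v:\varepsilon\in M_vfM_v\}.$$
The complement of a character is a two-sided ideal containing the constants. Every nonconstant idempotent lies above an atom. Hence an idempotent that belongs to no character is constant.

**Lemma 7.4.**

- *(a) If an idempotent $e$ belongs to a character $\chi$, then some atom below $e$ has character $\chi$. In particular, an atom belongs to no character but its own.*
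- *(b) For an arc $u\to v$, the preimage under $\pi_*$ of a character is a character.*

*Proof.* (a) Let $\chi$ be the character of $\varepsilon$, and write $\varepsilon=aeb$. Then $\varepsilon'=eb\varepsilon ae$ is an idempotent below $e$, and $a\varepsilon'b=\varepsilon$. So $\varepsilon$ and $\varepsilon'$ generate the same ideal. The assignment $f\mapsto\varepsilon afb\varepsilon$ takes idempotents below $\varepsilon'$ to idempotents below $\varepsilon$ of the same rank. Thus $\varepsilon'$ is an atom with character $\chi$.

(b) Let $\chi$ be the character of $\varepsilon\in M_v$. Choose $\eta\in M_u$ of least rank with $\pi_*\eta=\varepsilon$. Passing to a power, we may assume that $\eta$ is idempotent.

If $\eta\in M_ufM_u$, then $\pi_*f\in\chi$. Conversely, if $\pi_*f\in\chi$, then $\pi_*(afb)=\varepsilon$ for some $a,b\in M_u$. By the choice of rank, $\eta afb\eta$ permutes the range of $\eta$. So one of its powers is $\eta$, and $\eta\in M_ufM_u$.

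It remains to show that $\eta$ is an atom. Suppose $\eta'<\eta$ is nonconstant, and take $c$ in its range. Then $\pi_*\eta'<\varepsilon$, so $\pi_*\eta'$ is the constant $\pi(c)$. The map $h=\eta\,[\mathrm{id},\eta',c]\,\eta$ therefore has $\pi_*h=\varepsilon$. But $h$ sends the whole range of $\eta'$ to $c$, so its rank is smaller than that of $\eta$. This is a contradiction. ∎

Join $(v,\chi)$ to $(u,\pi_*^{-1}\chi)$ for every arc $u\to v$ and every character $\chi$ of $M_v$. Call the connected components *classes*.

A class has at most one character at each node. Indeed, a path from $(v,\chi)$ to $(v,\chi')$ lies over a closed walk. Given a map $F_v(\cdot,\mathbf a)$, lift this walk in $I^l$ from $\mathbf a$ to $\mathbf a$. Membership in the characters is preserved at every step, so the map lies in $\chi$ exactly when it lies in $\chi'$.

A class $\lambda$ thus consists of a connected set of nodes $V_\lambda$ and characters $\lambda_v$ for $v\in V_\lambda$. If $u\to v$ and $v\in V_\lambda$, then $u\in V_\lambda$ and $\lambda_u=\pi_*^{-1}\lambda_v$.

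For $a,a'\in I_v$, write $a\sim_\lambda a'$ if
$$F_v(\cdot,a,\mathbf b)\in\lambda_v\iff F_v(\cdot,a',\mathbf b)\in\lambda_v$$
for all actions $F$ and all $\mathbf b$. Polymorphisms of $I$ can be substituted for parameters of actions, so they preserve this equivalence. Along an arc inside $V_\lambda$, we have $a\sim_\lambda a'$ if and only if $\pi(a)\sim_\lambda\pi(a')$. We call $\lambda$ *inert* if $\sim_\lambda$ is the full relation at one node of $V_\lambda$, and hence at all of them.

**Proposition 7.5.** *Every class is inert.*

*Proof.* Suppose a class $\kappa$ is not inert. Below, $K$ denotes a nonempty subset of $V_\kappa$ that induces a connected subgraph.

A *map on $K$* is a family $f_v\in M_v$, for $v\in K$, with $\pi_*f_u=f_v$ along the arcs inside $K$. Maps on $K$ are closed under composition and under $[\cdot,\cdot,\cdot]$. If $K\subseteq V_\lambda$, then whether $f_v\in\lambda_v$ does not depend on $v\in K$, and we write $f\in\lambda$. An *expression* $\Phi(f)$ is built from $f$ and fixed members of $M_v$ by composition and $[\cdot,\cdot,\cdot]$.

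**Claim 1.** *For $v\in K$ and $f\in M_v$ there is a map $\hat f$ on $K$ such that*
$$\Phi(\hat f_v)\in\lambda_v\iff\Phi(f)\in\lambda_v$$
*for every expression $\Phi$ and every class $\lambda$ with $K\subseteq V_\lambda$.*

Let $\sim$ be the intersection of the equivalences $\sim_\lambda$ over these classes. It is not full at any node of $K$, since $\kappa$ is one of the classes. The arcs inside $K$ induce bijections between the sets of $\sim$-blocks. By cycle-consistency, closed walks induce the identity. So every block at $v$ extends to a piece on $K$ whose sets are blocks.

This piece is consistent. It is Taylor, because blocks are closed under the idempotent polymorphisms of $I$. Its sets have fewer than $d$ elements, so it has a solution by the inductive hypothesis.

Write $f=F_v(\cdot,a_1,\dots,a_l)$. Choose solutions $s^i$ of $I$ on $K$ with $s^i_v\sim a_i$, and put $\hat f=F(\cdot,s^1,\dots,s^l)$. For each expression we have $\Phi(F_v(\cdot,\mathbf y))=F'_v(\cdot,\mathbf y,\mathbf b)$, with an action $F'$ and a fixed tuple $\mathbf b$. Changing the parameters $\mathbf y$ one at a time proves Claim 1.

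Call an idempotent map $e$ on $K\subseteq V_\lambda$ *$\lambda$-pure* if, for each $v\in K$, the only character containing $e_v$ is $\lambda_v$.

**Claim 2.** *Let $U$ be a set of nodes and $\mu$ a class. Let $K\subseteq V_\kappa$ be a connected component of $U\cap V_\mu$. Suppose that $e$ is a $\mu$-pure idempotent on $K$ and that $f$ is any map on $K$. Put $h=[\mathrm{id},e,ef]$ on $K$ and $h=\mathrm{id}$ on $U\setminus K$. Then $\pi_*h_u=h_v$ along all arcs inside $U$, and $he=efe$ on $K$.*

No arc enters $K$ from $U\setminus K$, since its tail would belong to $V_\mu$. Consider an arc $u\to v$ from $K$ to $U\setminus K$. Then $v\notin V_\mu$, so no character at $v$ has preimage $\mu_u$. By purity and Lemma 7.4(b), the idempotent $\pi_*e_u$ belongs to no character. It is therefore a constant $c$, and $\pi_*h_u=[\mathrm{id},c,c]=\mathrm{id}$. Finally, $he=[e,e,efe]=efe$. This proves Claim 2.

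**Claim 3.** *If $K\subseteq V_\lambda$, then below every idempotent map $e\in\lambda$ on $K$ there is a $\lambda$-pure one.*

We use induction on $|K|$, for all classes simultaneously. Replace $e$ by a minimal idempotent below it that still lies in $\lambda$. Suppose $e_v\in\mu_v$ for some $v\in K$ and some class $\mu\ne\lambda$.

By Lemma 7.4(a), choose an atom $\varepsilon\le e_v$ with character $\lambda_v$. Note that $\varepsilon\notin\mu_v$. Let $K'$ be the component of $v$ in $K\cap V_\mu$, and let $\hat\varepsilon$ be the map on $K'$ given by Claim 1. That claim applies on $K'$ to both $\lambda$ and $\mu$. In particular $\hat\varepsilon\notin\mu$.

Suppose first that $K'=K$, and put $e_1=(e\hat\varepsilon e)^N\le e$. With $\varepsilon$ in place of $\hat\varepsilon_v$, this expression equals $\varepsilon$ at $v$. So $e_1\in\lambda$. Also $e_1\notin\mu$, so $e_1\ne e$. This contradicts the minimality of $e$.

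Suppose now that $K'\ne K$. By induction there is a $\mu$-pure idempotent $e'$ on $K'$ below the restriction of $e$. By Claim 2,
$$h=[\mathrm{id},e',e'\hat\varepsilon]$$
extends by identities to a map on $K$. Put $e_1=(ehe)^N\le e$.

The map $h^0=[\mathrm{id},e'_v,e'_v\varepsilon]$ satisfies $h^0\varepsilon=\varepsilon$. Hence $(e_vh^0e_v)^N\varepsilon=\varepsilon$, and so $(e_vh^0e_v)^N\in\lambda_v$. By Claim 1, $e_1\in\lambda$.

On $K'$, however, $e_1e'$ has the factor $he'=e'\hat\varepsilon e'$. So $e_1e'\notin\mu$, whereas $ee'=e'\in\mu$. Thus $e_1\ne e$, which again contradicts minimality. This proves Claim 3.

Apply Claim 3 to the identity on $V_\kappa$ to obtain a $\kappa$-pure idempotent $e$. Apply Claim 1 to a constant to obtain a map $f\notin\kappa$ on $V_\kappa$. Claim 2, with $U$ the set of all nodes, gives an endomorphism $h$ of $T$ with $he=efe\notin\kappa$ on $V_\kappa$. By Proposition 4.3, $h$ is bijective, so $h^N=\mathrm{id}$. Then $e=h^Ne\notin\kappa$, a contradiction. ∎

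*Proof of Theorem 4.6.* By Proposition 7.5, whether $F_v(\cdot,\mathbf a)$ belongs to a given character does not depend on $\mathbf a$.

**The retraction.** For each node choose an action that yields a constant there, and compose all these actions into one action $F$. At every node $v$, some choice of parameters makes $F_v(\cdot,\mathbf a)$ constant. Therefore no map $F_v(\cdot,\mathbf a)$ belongs to a character, and all the maps $F_v(\cdot,\mathbf a)^N$ are constant.

Sending $a\in I_v$ to the value of $F_v(\cdot,a,\dots,a)^N$ defines a homomorphism $I\to T$. Its restriction to $T$ is an automorphism. Composing with the inverse of this automorphism gives a retraction $\psi$.

**Twins of the identity.** The rest of the proof is the familiar passage from twin polynomials to nilpotence (cf. [12]). Fix a node $v$ and work in $(T_v;[\cdot,\cdot,\cdot])$. Every term $t(x,\mathbf y)$ gives an action $t(x,\psi(\mathbf y))$. We claim:
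$$\text{if }t(\cdot,\mathbf a)\text{ is the identity, then }t(\cdot,\mathbf b)\text{ is a permutation for all }\mathbf b.\tag{2}$$

Otherwise the idempotent $f=t(\cdot,\mathbf b)^N$ has $f(x_0)=c\ne x_0$ for some $x_0$. The map $[\mathrm{id},f,c]$ fixes both $x_0$ and $c$. Its $N$th power is thus a nonconstant idempotent, so the map belongs to a character. Changing the parameters from $\mathbf b$ to $\mathbf a$ turns it into the constant $c$, which belongs to none. This proves (2).

**Nilpotence.** Let $\alpha\prec\beta$ be a covering pair of congruences, and suppose that $\beta/\alpha$ is not central. Fix $(u,u')\in\beta\setminus\alpha$. By the failure of the term condition, and by Fact 5.5(a) modulo $\alpha$, there are a polynomial $r$ and tuples $\mathbf a,\mathbf b$ such that
$$r(u,\mathbf a)\equiv r(u',\mathbf a),\qquad r(u,\mathbf b)\not\equiv r(u',\mathbf b)\pmod\alpha.$$
The second pair generates $\beta$ over $\alpha$. After composing $r$ with a unary polynomial, we may therefore assume $r(u,\mathbf b)\equiv u$ and $r(u',\mathbf b)\equiv u'$.

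The polynomial $x\mapsto[x,r(x,\mathbf b),r(x,\mathbf a)]$ becomes the identity when $\mathbf b$ is replaced by $\mathbf a$. By (2) it is a permutation, so it permutes the $\alpha$-classes. Yet it identifies $u$ and $u'$ modulo $\alpha$, a contradiction. Hence all covering pairs are central, and the algebra is nilpotent. ∎

### 7.5 Nilpotent targets

*Proof of Proposition 4.7.* Suppose some $T_v$ is not a singleton, and let $p$ be a prime dividing its size. Choose coordinates on all the sets as in Fact 5.5(c). Call a coordinate a *$p$-coordinate* if its group is $\mathbb Z/p$. In each coordinate, a term operation is the corresponding affine expression plus a function of the earlier coordinates.

Choose $k\ge1$ that is $1$ modulo $p$ and $0$ modulo all other primes up to $D$. Define
$$t_0(x,o)=o,\qquad t_{j+1}(x,o)=[x,o,t_j(x,o)],\qquad e_o=t_k(\cdot,o)^N.$$
Let $U_o$ be the range of $e_o$. It contains $o$ and is fixed pointwise by $e_o$. Up to a function of the earlier coordinates, $e_o(x)_i$ equals $x_i$ for a $p$-coordinate and $o_i$ for any other coordinate. So on $U_o$ each coordinate of the second kind is determined by the earlier ones.

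For $a,o$ at the same node, define
$$L_{a,o}\colon U_o\to U_o,\qquad L_{a,o}(x)=e_o([a,o,x]).$$
Fix $o$, and let $L$ be a composition of such maps. In each $p$-coordinate, $L$ adds a function of the earlier coordinates. If $L^q$ fixes the first $i-1$ coordinates throughout $U_o$, then $L^{qp}$ fixes the first $i$. So $L$ is a permutation whose order is a power of $p$.

The maps $L_{a,o}$ therefore generate a $p$-group of permutations of at most $D$ points. Hence, for $o\in T_u$, the assignment $a\mapsto L_{a,o}$ extends to an action of $G_p(T_u)$ on $U_o$.

Take a $p$-solution $w$, and let $g_u(o)$ be the image of $o$ under $w_u$ in this action. The maps $\pi$ send $U_o$ into $U_{\pi(o)}$ and satisfy $\pi L_{a,o}=L_{\pi(a),\pi(o)}\pi$. So $g$ is an endomorphism of $T$.

At the chosen node, write $w_v=a_1\cdots a_\ell$, where $\ell\equiv1\pmod p$. For a $p$-coordinate $i$, the affine part of $g_v(o)_i$ is
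$$\sum_{j=1}^{\ell}(a_j)_i+(1-\ell)\,o_i,$$
which does not depend on $o$. Thus the first $i$ coordinates of $g_v(o)$ are determined by the first $i-1$ coordinates of $o$. So $g_v$ is not surjective, a contradiction. ∎

This completes the proofs of Theorems 4.2, 3.1 and 1.2.

## 8 Conclusion

We have shown that every CSP on the tractable side of the dichotomy can be decided within the classical time bound for linear equations. The algorithm is simple and does not use the polymorphisms of the template. Three questions remain.

First, fixing the variables one at a time finds a solution in time $O(mn^\omega)$. Can the extra factor $n$ be removed?

Second, we prove no lower bound. Sparse linear systems over finite fields can be solved in nearly quadratic randomized time [18], which is better than our bound unless the matrix multiplication exponent is $2$. Can the $p$-group tests be performed equally fast?

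Finally, our constants grow very quickly with the size of the template, including the arity of its relations. The algorithm of [4] has a much better dependence on these parameters. Can the two advantages be combined?
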